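\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\qq}{\mathfrak q}
\newcommand{\bx}{\square}
\newcommand{\eqd}{\overset{\rm d}{=}}
\newcommand{\ME}{{\rm ME}}
\newcommand{\CE}{{\rm CE}}

\begin{document}

\title[A duality in law for $\beta$ ensembles]{On a duality in law for the Gaussian $\beta$ ensemble \\
at every rational $\beta$, and a $(q,t)$ generalisation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Many identities for averages relate the Gaussian $\beta$ ensemble to the ensemble with parameter $4/\beta$.
We show that for every rational $\beta$ there is such a relation for the joint law of the eigenvalues:
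keeping every $r$-th eigenvalue at $\beta=2s/r$ gives the same random vector as keeping every $s$-th
eigenvalue at $\beta=2r/s$. The case $s=1$ is due to Mehta, Dyson, Forrester and Rains. No other two values
of $\beta$ are related in this way. The identity also holds for the Laguerre, Jacobi and circular ensembles,
and for the Sine$_\beta$ and Airy$_\beta$ processes. It implies, for every real $\beta>0$, that the soft edge
spectra at $\beta$ and $4/\beta$ interlace in the stochastic order. These results are derived from a $(q,t)$
identity for Macdonald measures, which also shows that the Jack measure with rational parameter becomes
invariant under transposition after coarse graining.
\end{abstract}

\maketitle

\section{Introduction}

The eigenvalues of the classical random matrix ensembles have a probability density function (PDF) on
$x_1<\dots<x_N$ proportional to
\begin{equation}\label{1.1}
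\prod_{l=1}^N w(x_l)\prod_{1\le i<j\le N}|x_j-x_i|^\beta .
\end{equation}
For $\beta>0$ we denote this law by $\ME_{\beta,N}(w)$. The choice $w(x)=e^{-\beta x^2/2}$ gives the Gaussian
$\beta$ ensemble. The circular ensemble $\CE_{\beta,N}$ consists of $N$ points on the unit circle, with PDF
proportional to $\prod_{i<j}|z_j-z_i|^\beta$; see \cite{Fo10}.

The parameters $\beta$ and $4/\beta$ are linked by a number of dualities, surveyed in \cite{Fo25}. For example,
the spectral moments of the Gaussian $\beta$ ensemble, which are polynomials in $N$, satisfy \cite{DE06}
\begin{equation}\label{1.2}
m_{N,2k}(\beta)=(-2/\beta)^{k+1}\,m_{-\beta N/2,\,2k}(4/\beta),
\end{equation}
and there is a companion formula for averages of Jack polynomials \cite{DE06,De09}. Byun and Forrester
\cite{BF25} have obtained $(q,t)$ versions of both from the superintegrability property, on which see also
\cite{CM25,LWYZ25}. These identities involve a continuation in the parameters, such as the negative dimension
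in \eqref{1.2}. One would like to know whether the random eigenvalues themselves are related.

This is known when $\beta$ or $4/\beta$ is an even integer. Mehta and Dyson \cite{MD63} found that alternate
points of $\CE_{1,2n}$ form $\CE_{4,n}$, and Forrester and Rains \cite{FR01} gave the versions on the real line.
Forrester \cite{Fo09} then proved that every $r$-th eigenvalue at $\beta=2/r$ gives the ensemble with $\beta=2r$.
In all these results one of the two ensembles is left intact, so that the integral over the discarded eigenvalues
has a product form. We are not aware of an identity in law for any other $\beta$. Our main result supplies one
for every rational $\beta$, by discarding eigenvalues on both sides.

\begin{theorem}\label{T1}
Let $r,s,n$ be positive integers, and let $w_k(x)$ be one of
\[
e^{-kx^2}\ \ (x\in\mathbb R),\qquad x^{kA-2}e^{-kx}\ \ (x>0),\qquad x^{kA-2}(1-x)^{kB-2}\ \ (0<x<1),
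\]
where $A,B>1/\min(r,s)$. If $\mathbf x$ has law $\ME_{2s/r,\,r(n+1)-1}(w_s)$ and $\mathbf y$ has law
$\ME_{2r/s,\,s(n+1)-1}(w_r)$, then
\begin{equation}\label{1.3}
(x_r,x_{2r},\dots,x_{nr})\ \eqd\ (y_s,y_{2s},\dots,y_{ns}).
\end{equation}
\end{theorem}

The simplest new case says that the median of five eigenvalues at $\beta=4/3$ has the law of the median of three
eigenvalues at $\beta=3$. Proposition \ref{P4} below shows that, for $n\ge3$, the pairs $(2s/r,2r/s)$ are the only
distinct parameters which admit such an identity.

For a configuration on the circle or on the line, let $\mathcal D_r$ be the operation of numbering the points
consecutively and keeping one residue class modulo $r$, chosen uniformly at random.

\begin{theorem}\label{T2}
For all positive integers $r,s,n$ we have $\mathcal D_r\,\CE_{2s/r,\,rn}\eqd\mathcal D_s\,\CE_{2r/s,\,sn}$.
\end{theorem}

Both theorems pass to the universal local limits. Let ${\rm Sine}_\beta$ be the bulk limit with unit density
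\cite{KS09,VV09}. The soft edge limit is the spectrum $\Lambda_1(\beta)<\Lambda_2(\beta)<\cdots$ of the stochastic
Airy operator \cite{RRV11}, so that $-\Lambda_1(\beta)$ has the Tracy--Widom $\beta$ law. Put
$E_k(\beta):=\beta^{1/3}\Lambda_k(\beta)$.

\begin{coro}\label{C1}
For all positive integers $r,s$,
\[
\tfrac1r\,\mathcal D_r\,{\rm Sine}_{2s/r}\ \eqd\ \tfrac1s\,\mathcal D_s\,{\rm Sine}_{2r/s},
\qquad
\big(E_{kr}(2s/r)\big)_{k\ge1}\ \eqd\ \big(E_{ks}(2r/s)\big)_{k\ge1}.
\]
\end{coro}

Because all rationals are available, there is a consequence for irrational $\beta$ too.

\begin{coro}\label{C2}
Let $\beta>0$ be real and $k,l\ge1$. Then $E_k(\beta)$ is stochastically dominated by $E_l(4/\beta)$ if and only
if $k\beta\le 2l$. The two have the same law if and only if $k\beta=2l$.
\end{coro}

Our proofs take place at the $(q,t)$ level. For a partition $\lambda$, let $\mathsf a,\mathsf l$ be the arm and leg
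lengths of a cell. In the notation of \cite{BF25}, put
\[
h_\lambda=\prod_{\bx\in\lambda}(1-q^{\mathsf a}t^{\mathsf l+1}),\qquad
h'_\lambda=\prod_{\bx\in\lambda}(1-q^{\mathsf a+1}t^{\mathsf l}),\qquad
(u)_\lambda=\prod_{(i,j)\in\lambda}(t^{i-1}-uq^{j-1}).
\]
We consider the Macdonald measure
\begin{equation}\label{1.4}
\mathsf M^{(q,t)}_{u,v,z}(\lambda)\ \propto\ z^{|\lambda|}\,\frac{(u)_\lambda\,(v)_\lambda}{h_\lambda\,h'_\lambda},
\end{equation}
normalised to have total mass one. For general $u,v$ its values are formal power series in $z$. For the parameters
of \S\ref{S2.1} it is a probability measure, the $(q,t)$ Jacobi ensemble. The role of discarding eigenvalues is
played by the coarse grained diagram
\[
[\lambda]_{r,s}:=\{(i,j):(ri,sj)\in\lambda\},
\]
which is the partition with parts $\lfloor\lambda_r/s\rfloor,\lfloor\lambda_{2r}/s\rfloor,\dots$

\begin{theorem}\label{T3}
Let $r,s$ be coprime, $0<p<1$, and $(q,t)=(p^r,p^s)$. For all $u,v$ and every partition $\tau$,
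\begin{equation}\label{1.5}
\mathsf M^{(q,t)}_{u,v,z}\big([\lambda]_{r,s}=\tau\big)
=\mathsf M^{(t,q)}_{ut/q,\;vt/q,\;zq/t}\big([\lambda]_{s,r}=\tau\big).
\end{equation}
\end{theorem}

A second degeneration is Kerov's Jack measure \cite{Ke00} on partitions of $m$, which is proportional to
$\prod_\bx(\alpha\mathsf a+\mathsf l+1)^{-1}(\alpha\mathsf a+\mathsf l+\alpha)^{-1}$. Transposition changes
$\alpha$ to $1/\alpha$, so it is a symmetry only in the Plancherel case $\alpha=1$. Coarse graining restores it.

\begin{coro}\label{C3}
Let $r,s$ be coprime, and let $\lambda$ have the Jack measure on partitions of $m$ with $\alpha=r/s$. Then
$[\lambda]_{r,s}$ and its conjugate have the same law. In particular
$\Pr(\lambda_{kr}\ge ls)=\Pr(\lambda_{lr}\ge ks)$ for all $k,l\ge1$.
\end{coro}

The idea behind Theorem \ref{T3} is as follows. The mass of the partitions containing a given diagram $\sigma$ is
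a contour integral, whose integrand depends only on the corners of $\sigma$. When $\sigma$ is a union of
$r\times s$ blocks, the poles inside the contour describe one side of \eqref{1.5} and the poles outside describe
the other. The obstacle is that the two families of poles collide precisely when $q^s=t^r$. We overcome it by
moving the corners in such a way that zeros of the integrand keep the families apart.

The paper is organised as follows. In \S\ref{S2.1} superintegrability is used to connect \eqref{1.4} with
\eqref{1.1}. The facts needed about contents and hooks are collected in \S\ref{S2.2}, and the contour integral is
evaluated in \S\ref{S2.3}. The two families of poles are compared in \S\ref{S3.1}, and their collision is treated
in \S\ref{S3.2}. Theorem \ref{T3} and Corollary \ref{C3} are proved in \S\ref{S3.3}, Theorem \ref{T1} in
\S\ref{S3.4}, and Theorem \ref{T2} in \S\ref{S3.5}. Section \ref{S4} contains the proofs of Corollaries \ref{C1}
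and \ref{C2}, and the converse to Theorem \ref{T1}.

\section{Preliminaries relating to the ensembles and to sums over partitions}

\subsection{The $(q,t)$ Jacobi ensemble and its superintegrability}\label{S2.1}

Let $0<q<1$, $t=q^{\beta/2}$ and $a,b>-1$, and choose
\begin{equation}\label{2.1}
u=t^N,\qquad v=q^{b+1}t^{N-1},\qquad z=q^{a+1}.
\end{equation}
The weights \eqref{1.4} are then positive when $\lambda$ has at most $N$ parts, and zero otherwise. To such a
$\lambda$ attach the points $x_i(\lambda)=q^{\lambda_i}t^{N-i}$, which satisfy
$0<x_1(\lambda)<\dots<x_N(\lambda)\le1$. The following limit is known \cite{FR05,BG15}, and we include a short
derivation.

\begin{proposition}\label{P1}
With the parameters \eqref{2.1} the weights \eqref{1.4} are summable. As $q\to1$, the law of $\mathbf x(\lambda)$
converges weakly to $\ME_{\beta,N}(x^a(1-x)^b)$.
\end{proposition}

\begin{proof}
Let $P_\lambda$ be the Macdonald polynomial. The evaluation formula, the Cauchy identity and the symmetry relation
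\cite[Ch.~VI, (6.17), (4.13), (6.6)] give $P_\lambda(\mathbf x(\emptyset))=(t^N)_\lambda/h_\lambda$ and
\[
\sum_\lambda\frac{(v)_\lambda}{h'_\lambda}P_\lambda(\mathbf y)=\prod_{i=1}^N\frac{(vy_i;q)_\infty}{(y_i;q)_\infty}
\quad(|y_i|<1),\qquad
\frac{P_\kappa(\mathbf x(\lambda))}{P_\kappa(\mathbf x(\emptyset))}
=\frac{P_\lambda(\mathbf x(\kappa))}{P_\lambda(\mathbf x(\emptyset))}.
\]
Taking $\mathbf y=z\,\mathbf x(\emptyset)$ proves summability. Taking $\mathbf y=z\,\mathbf x(\kappa)$ gives the
superintegrability formula
\[
\big\langle P_\kappa(\mathbf x(\lambda))\big\rangle
=P_\kappa(\mathbf x(\emptyset))\prod_{i=1}^N
\frac{(q^{a+1}t^{N-i};q)_{\kappa_i}}{(q^{a+b+2}t^{2N-i-1};q)_{\kappa_i}} .
\]
As $q\to1$, $P_\kappa$ tends to the Jack polynomial $P^{(2/\beta)}_\kappa$, and the right hand side tends to
\[
P^{(2/\beta)}_\kappa(1,\dots,1)\prod_{i=1}^N
\frac{(a+1+\beta(N-i)/2)_{\kappa_i}}{(a+b+2+\beta(2N-i-1)/2)_{\kappa_i}} .
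\]
By Kadell's integral \cite{Ka97}, this is the average of $P_\kappa^{(2/\beta)}$ in $\ME_{\beta,N}(x^a(1-x)^b)$.
Hence the averages of all symmetric polynomials converge. These polynomials are dense among the continuous
functions of ordered tuples in $[0,1]$.
\end{proof}

\subsection{Contents, corners and hooks}\label{S2.2}

Let $q_1,q_2$ be independent parameters, later to be set equal to $q,t^{-1}$, and let $\qq=q_1q_2$. The content of
the cell $\bx=(i,j)$ is $\chi_\bx=q_1^{j-1}q_2^{i-1}$. The function
\begin{equation}\label{2.2}
\omega(y)=\frac{(1-q_1y)(1-q_2y)}{(1-y)(1-\qq y)}\qquad\text{satisfies}\qquad
\omega(0)=\omega(\infty)=1,\quad \omega\big(1/(\qq y)\big)=\omega(y).
\end{equation}
For a partition $\lambda$ define
\begin{equation}\label{2.3}
Y_\lambda(\phi):=(1-1/\phi)\prod_{\bx\in\lambda}\omega(\chi_\bx/\phi)
=\frac{\prod_{\bx\ {\rm addable}}(1-\chi_\bx/\phi)}{\prod_{\bx\ {\rm removable}}(1-\qq\chi_\bx/\phi)}.
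\end{equation}
The second form is checked by adding one cell at a time. With $V_\lambda=\sum_{\bx\in\lambda}\chi_\bx$, it is
equivalent to
\[
U_\lambda:=1-(1-q_1)(1-q_2)V_\lambda=\sum_{\bx\ {\rm addable}}\chi_\bx-\sum_{\bx\ {\rm removable}}\qq\chi_\bx .
\]
Let $*$ denote inversion of $q_1$ and $q_2$. We need the standard identity \cite[Prop.~5.8 and its proof]{Na99}
\begin{equation}\label{2.4}
T_\lambda:=V_\lambda^*+\qq V_\lambda-(1-q_1)(1-q_2)V_\lambda V_\lambda^*
=\sum_{\bx\in\lambda}\big(q_1^{\mathsf a+1}q_2^{-\mathsf l}+q_1^{-\mathsf a}q_2^{\mathsf l+1}\big).
\end{equation}
Put
\[
D_\lambda:=\prod_{\bx\in\lambda}(1-q_1^{\mathsf a+1}q_2^{-\mathsf l})(1-q_1^{-\mathsf a}q_2^{\mathsf l+1}),
\]
and note that $D_\lambda\ne0$ when $0<q_1<1<q_2$. Let $\sigma\subset\lambda$ and write
$U_\sigma=\sum_kx_k-\sum_ky_k$ as above. With $S=V_\lambda-V_\sigma$ one has
$T_\lambda-T_\sigma=U_\lambda S^*+\qq U_\sigma^*S$. Replacing each monomial $y$ by a factor $1-y$ gives
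\begin{equation}\label{2.5}
\frac{D_\lambda}{D_\sigma}=\prod_{\bx\in\lambda/\sigma}Y_\lambda(\chi_\bx)\,
\frac{\prod_k(1-\qq\chi_\bx/x_k)}{\prod_k(1-\qq\chi_\bx/y_k)}.
\end{equation}

For any function $g$ write $g^\vee(\phi):=g(1/(\qq\phi))$. For $f$ in the span of $\phi^{-1},1,\phi$ define
\[
W_f(\lambda):=\frac{z^{|\lambda|}}{D_\lambda}\prod_{\bx\in\lambda}f(\chi_\bx).
\]
Now take $(q_1,q_2)=(q,t^{-1})$ and let $n(\lambda)=\sum_i(i-1)\lambda_i$. Then
$D_\lambda\prod_\bx(-t\chi_\bx)=t^{-2n(\lambda)}h_\lambda h'_\lambda$ and
$(u)_\lambda=t^{n(\lambda)}\prod_\bx(1-u\chi_\bx)$. The substitution $(\lambda,q,t)\mapsto(\lambda',t,q)$ preserves
$h_\lambda h_\lambda'$ and turns $(u)_\lambda$ into $t^{n(\lambda)}\prod_{\bx\in\lambda}(\chi_\bx-u)$. Hence, for
$f(\phi)=-(1-u\phi)(1-v\phi)/(t\phi)$,
\begin{equation}\label{2.6}
\mathsf M^{(q,t)}_{u,v,z}(\lambda)\propto W_f(\lambda),\qquad
\mathsf M^{(t,q)}_{ut/q,\;vt/q,\;zq/t}(\lambda')\propto W_{f^\vee}(\lambda).
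\end{equation}

\subsection{A contour integral for sums over partitions}\label{S2.3}

We also need tuples $\lambda=(\lambda^0,\dots,\lambda^d)$ of partitions, based at nonzero points $X_0,\dots,X_d$.
The cell $(i,j)$ of $\lambda^k$ then has content $X_kq_1^{j-1}q_2^{i-1}$, and
$Y_\lambda(\phi):=\prod_kY_{\lambda^k}(\phi/X_k)$. A single partition is the case $d=0$, $X_0=1$.

Call the parameters generic if $q_1,q_2,X_1/X_0,\dots,X_d/X_0$ are multiplicatively independent. Distinct cells
then have distinct contents. By \eqref{2.3}, the nonzero zeros and poles of $Y_\lambda$ are contents of cells
outside $\lambda$. So for tuples $\sigma\subset\lambda$ we may define
\[
c_{\lambda/\sigma}:=\prod_{\bx\in\lambda/\sigma}Y_\lambda(\chi_\bx)^{-1}.
\]
For a symmetric function $F$, let $F(\lambda/\sigma)$ be its value at the contents of $\lambda/\sigma$. Put
$\gamma=(1-q_1)(1-q_2)/(1-\qq)$. For empty $\sigma$ the next lemma is Nekrasov's residue formula \cite{Ne03,FM18};
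skew versions occur in the theory of shuffle algebras \cite{Ne15}. We give a direct proof of the form required.

\begin{lemma}\label{L1}
Let the parameters be generic, with $|q_1|,|q_2|<1$ and $|X_k|<\rho$. Let $F(\phi_1,\dots,\phi_m)$ be symmetric,
with $(\phi_1\cdots\phi_m)^dF$ holomorphic near the polydisc $|\phi_i|\le\rho$. For every tuple $\sigma$,
\begin{equation}\label{2.7}
\frac1{m!\,\gamma^m}\oint_{|\phi_i|=\rho}\frac{F(\phi_1,\dots,\phi_m)}{\prod_{i\ne j}\omega(\phi_i/\phi_j)}
\prod_{i=1}^m\frac{d\phi_i}{2\pi{\rm i}\,\phi_iY_\sigma(\phi_i)}
=\sum_{\lambda\supset\sigma,\ |\lambda/\sigma|=m}c_{\lambda/\sigma}F(\lambda/\sigma).
\end{equation}
\end{lemma}

\begin{proof}
The function $1/(\phi Y_\sigma(\phi))$ vanishes to order $d$ at the origin. Its poles are at the contents of the
addable cells $\bx$ of $\sigma$, with residue $\gamma c_{(\sigma+\bx)/\sigma}$. This is the case $m=1$, and we
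continue by induction. For $|\zeta|>\rho$ let $\Omega=\prod_j\omega(\phi_j/\zeta)-1$. Partial fractions in $\zeta$,
together with \eqref{2.2}, give
\[
\Omega=\gamma\sum_{i=1}^m\bigg(\frac{\prod_{j\ne i}\omega(\phi_j/\phi_i)}{1-\phi_i/\zeta}
-\frac{\prod_{j\ne i}\omega(\phi_i/\phi_j)}{1-\qq\phi_i/\zeta}\bigg).
\]

We first evaluate the integral with $F$ replaced by $\Omega F$. By symmetry the sum may be replaced by $m$ times its
term $i=m$. Note that $1/\omega$ is holomorphic on the closed unit disc. In the first part, the factors left between
$\phi_m$ and $\phi_j$ are $1/\omega(\phi_m/\phi_j)$. We integrate over $\phi_m$ first. The residue at $\chi_\bx$
turns $Y_\sigma(\phi_j)$ into $Y_{\sigma+\bx}(\phi_j)$, and the induction hypothesis applies. In the second part the
factors left are $1/\omega(\phi_j/\phi_m)$. We apply the induction hypothesis to $\phi_1,\dots,\phi_{m-1}$ first. The
term indexed by $\mu$ turns $Y_\sigma(\phi_m)$ into $Y_\mu(\phi_m)$, and the case $m=1$ applies. The result is a
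linear combination of the $F(\lambda/\sigma)$, with coefficients
\begin{equation}\label{2.8}
\gamma\sum_{\substack{\bx\in\lambda\\ \text{addable to }\sigma}}
\frac{c_{(\sigma+\bx)/\sigma}\,c_{\lambda/(\sigma+\bx)}}{1-\chi_\bx/\zeta}
-\gamma\sum_{\substack{\bx\notin\sigma\\ \text{removable from }\lambda}}
\frac{c_{(\lambda-\bx)/\sigma}\,c_{\lambda/(\lambda-\bx)}}{1-\qq\chi_\bx/\zeta}.
\end{equation}
By \eqref{2.3}, $Y_\lambda(\zeta)/Y_\sigma(\zeta)$ has simple poles at exactly these points. From the definitions,
\[
c_{\lambda/(\sigma+\bx)}=c_{\lambda/\sigma}Y_\lambda(\chi_\bx),\qquad
c_{(\lambda-\bx)/\sigma}\,c_{\lambda/(\lambda-\bx)}
=c_{\lambda/\sigma}\prod_{\bx'\in(\lambda-\bx)/\sigma}\omega(\chi_\bx/\chi_{\bx'}).
\]
Therefore \eqref{2.8} is the partial fraction expansion of
$c_{\lambda/\sigma}(Y_\lambda(\zeta)/Y_\sigma(\zeta)-1)=c_{\lambda/\sigma}\Omega(\lambda/\sigma)$. This proves
\eqref{2.7} for $\Omega F$.

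We have $\log(1+\Omega)=\sum_{k\ge1}(1-q_1^k)(1-q_2^k)(\phi_1^k+\dots+\phi_m^k)/(k\zeta^k)$. So the coefficients of
$\Omega$ in $1/\zeta$ generate the ideal of symmetric polynomials without constant term. Expanding
$G=(\phi_1\cdots\phi_m)^dF$ in homogeneous polynomials, we see that the two sides of \eqref{2.7} differ by a fixed
multiple of $G(0)$. To find the multiple, take $G=\prod_i\prod_\bx(\phi_i-\chi_\bx)$, with $\bx$ running over the
addable cells of $\sigma$, so that $G(0)\neq0$. The sum vanishes, as every $\lambda/\sigma$ contains such a cell. The
integrand is a polynomial, times a function homogeneous of degree zero, times $d\phi_1\cdots d\phi_m$. So the integral
vanishes too.
\end{proof}

\begin{coro}\label{C4}
Let $F$ be symmetric in $m$ variables, with $(\phi_1\cdots\phi_m)^dF$ a polynomial. The sum over tuples
\[
\mathcal S(F):=\sum_{|\lambda|=m}c_{\lambda/\emptyset}F(\lambda)
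\]
is a polynomial in $X_0,\dots,X_d$, with coefficients rational in $q_1,q_2$.

Suppose further that $\sigma$ is a single partition with $U_\sigma=\sum_{k=0}^dx_k-\sum_{k=1}^dy_k$, and that
$F=F_0\prod_{i,k}(1-y_k/\phi_i)$ with $F_0$ a symmetric polynomial. Then at $X_k=x_k$ the value of $\mathcal S(F)$ is
$\sum c_{\lambda/\sigma}F_0(\lambda/\sigma)$, summed over single partitions $\lambda\supset\sigma$ with
$|\lambda/\sigma|=m$.
\end{coro}

\begin{proof}
The statements concern rational functions, so we may take generic $|q_1|,|q_2|<1$. The integral in \eqref{2.7} for
the empty tuple, expanded in powers of $X_k/\phi_i$, is a polynomial in the $X_k$ by homogeneity. At $X_k=x_k$ it is,
by \eqref{2.3}, the integral for $F_0$ and the single partition $\sigma$.
\end{proof}

\section{Proofs of the duality identities}

\subsection{Exchanging the inside and the outside of the contour}\label{S3.1}

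Let $H$ be a Laurent polynomial with exponents between $-d-1$ and $d+1$, so that
\[
g(\phi)=\frac{H(\phi)}{\prod_{k=0}^d(1-X_k/\phi)(1-\qq\phi/X_k)}
\]
is finite at $0$ and $\infty$. The function $g^\vee$ has the same form, with numerator $H^\vee$ and base points
$1/X_k$. Define $Z(g)=\sum_{m\ge0}z^mZ_m(g)$ by the sum over tuples
\begin{equation}\label{3.1}
Z_m(g):=\sum_{|\lambda|=m}c_{\lambda/\emptyset}\prod_{\bx\in\lambda}\frac{H(\chi_\bx)}{\prod_k(1-\qq\chi_\bx/X_k)}.
\end{equation}
Put $g_k(\phi)=(1-X_k/\phi)(1-\qq\phi/X_k)g(\phi)$. By \eqref{2.5} with $\sigma$ empty, the summand equals
\begin{equation}\label{3.2}
\prod_{k=0}^d\bigg(\frac1{D_{\lambda^k}}\prod_{\bx\in\lambda^k}g_k(\chi_\bx)\bigg)
\prod_{k\ne l}\ \prod_{\bx\in\lambda^k,\ \bx'\in\lambda^l}\frac1{\omega(\chi_\bx/\chi_{\bx'})}.
\end{equation}
Thus, apart from monomials, its denominator consists of the $D_{\lambda^k}$ and of factors
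\begin{equation}\label{3.3}
1-q_1^{i}q_2^{j}X_k/X_l,\qquad k\ne l,\quad i,j\in\mathbb Z .
\end{equation}

The series $Z(g)$ is a Nekrasov partition function. The next proposition is a $K$-theoretic form of the wall-crossing
formula of Ito, Maruyoshi and Okuda \cite{IMO13} and Ohkawa \cite{Oh18}. It involves the sums over single partitions
\[
\mathcal A_+(y)=\sum_\lambda\frac{(-y)^{|\lambda|}}{D_\lambda}\prod_{\bx\in\lambda}\qq\chi_\bx,\qquad
\mathcal A_-(y)=\sum_\lambda\frac{(-y)^{|\lambda|}}{D_\lambda}\prod_{\bx\in\lambda}\chi_\bx^{-1}.
\]

\begin{proposition}\label{P2}
The formal series $\mathcal A_+(zg(0))\,\mathcal A_-(zg(\infty))\,Z(g)$ is unchanged by $g\mapsto g^\vee$.
\end{proposition}

\begin{proof}
Suppose first that $g(0)=g(\infty)=0$. Take generic parameters with $|q_1|,|q_2|<1$ and $|\qq|<|X_k|<1$. By
Lemma \ref{L1} with $\rho=1$,
\[
Z_m(g)=\frac1{m!\,\gamma^m}\oint_{|\phi_i|=1}\ \prod_{i\ne j}\frac1{\omega(\phi_i/\phi_j)}
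\prod_{i=1}^m\frac{g(\phi_i)\,d\phi_i}{2\pi{\rm i}\,\phi_i}.
\]
The substitution $\phi_i\mapsto1/(\qq\phi_i)$ gives the same integral for $g^\vee$ with $\rho=1/|\qq|$, and by
Lemma \ref{L1} this is $Z_m(g^\vee)$. Hence $Z_m(g)=Z_m(g^\vee)$ as rational functions.

In general let $e(\phi)=(1-\varepsilon/\phi)^{-1}(1-\varepsilon/(\qq\phi))^{-1}$. The function $gee^\vee$ has the two
additional base points $\varepsilon$ and $1/\varepsilon$, and it vanishes at $0$ and $\infty$. So
$Z(gee^\vee)=Z(g^\vee ee^\vee)$. Now let $\varepsilon\to0$ in \eqref{3.2}. The factors $\omega$ linking either new
partition to any other partition tend to $1$, as do $e$ and $e^\vee$ on the cells of the old partitions. A cell of
content $\varepsilon\chi$ in the partition based at $\varepsilon$ contributes $-\qq\chi\, g(0)$ in the limit. A cell of
content $\chi/\varepsilon$ in the partition based at $1/\varepsilon$ contributes $-g(\infty)/\chi$. Hence $Z(gee^\vee)$
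tends, coefficient by coefficient, to the series in the statement. The same applies to $g^\vee$.
\end{proof}

\subsection{The collision of poles at $q^s=t^r$}\label{S3.2}

Fix coprime $r,s$, a number $0<p<1$, and $f$ in the span of $\phi^{-1},1,\phi$. Given a partition $\tau$, let $\sigma$
be obtained by replacing each cell of $\tau$ by a block with $r$ rows and $s$ columns. Denote the removable cells of
$\sigma$ by $(R_k,C_k)$, where
\[
R_1>\dots>R_d>R_{d+1}:=0,\qquad 0=:C_0<C_1<\dots<C_d .
\]
The $R_k$ are multiples of $r$, and the $C_k$ are multiples of $s$. We have
$U_\sigma=\sum_{k=0}^dx_k-\sum_{k=1}^dy_k$ with
\[
x_k=q_1^{C_k}q_2^{R_{k+1}},\qquad y_k=q_1^{C_k}q_2^{R_k}.
\]
Introduce variables $\xi_0,\dots,\xi_d$, take the base points $X_k=\xi_kx_k$, and put $\delta=q_1^sq_2^r$. Define
\begin{equation}\label{3.4}
g_{\tau,f}(\phi):=f(\phi)\,
\frac{\prod_{k=1}^d\big(1-\xi_{k-1}y_k/\phi\big)\big(1-\qq\phi/(\delta\xi_ky_k)\big)}
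{\prod_{k=0}^d(1-X_k/\phi)(1-\qq\phi/X_k)} .
\end{equation}
Of the two zeros belonging to the corner $y_k$, one moves with $X_{k-1}$ and the other with $X_k$. We are interested
in the point
\[
o:\qquad (q_1,q_2,\xi_0,\dots,\xi_d)=(p^r,p^{-s},1,\dots,1),
\]
at which $\delta=1$ and individual terms of \eqref{3.1} may be singular.

Let $\mathcal E(\tau)$ be the set of partitions $\nu\supset\tau$ such that $(i+1,j+1)\notin\nu$ for every removable
cell $(i,j)$ of $\tau$. Thus $[\lambda]_{r,s}\in\mathcal E(\tau)$ means that $\lambda\supset\sigma$ and that $\lambda$
contains none of the cells $(R_k+r,C_k+s)$.

\begin{proposition}\label{P3}
Each $Z_m(g_{\tau,f})$ is holomorphic at $o$, and at that point
\begin{equation}\label{3.5}
W_f(\sigma)\,Z(g_{\tau,f})=\sum_{\lambda:\ [\lambda]_{r,s}\in\mathcal E(\tau)}W_f(\lambda).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the factors $1-\qq\chi_\bx/X_l$ which vanish at $o$.}
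Let $H$ be the numerator of \eqref{3.4}, including $f$. It vanishes at the cell $(1,C_{k+1}-C_k+1)$ of $\lambda^k$ when
$k<d$, and at the cell $(R_k-R_{k+1}+r,s)$ of $\lambda^k$ when $k>0$. Only tuples which avoid these cells contribute to
\eqref{3.1}.

Let $(i,j)$ be a cell of $\lambda^k$ in such a tuple, and suppose that $\qq\chi=X_l$ at $o$. This says
$x_kp^{rj-si}=x_l$. At $o$, all the $x_k$ are integer powers of $p^{rs}$. By coprimality, $r\,|\,i$ and $s\,|\,j$. The
excluded cells then force $j\le C_{k+1}-C_k$ if $k<d$, and $i\le R_k-R_{k+1}$ if $k>0$. On the other hand,
\[
\log_p(x_{k+1}/x_k)=r(C_{k+1}-C_k)+s(R_{k+1}-R_{k+2}).
\]
It follows that neither $l>k$ nor $l<k$ is possible. Hence $l=k$ and $(i,j)=(re,se)$ for an integer $e\ge1$. For this
cell, $1-\qq\chi/X_k=1-\delta^e$ identically. So if $\lambda^k$ has $e_k$ cells of the form $(re,se)$, the product of
the factors which vanish at $o$ is $\prod_k(\delta;\delta)_{e_k}$.

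\emph{Step 2: holomorphy.}
Call the numbers $X_kq_1^{j-1}q_2^{i-1}$ with $1\le i,j\le m$ nodes. Choose small disjoint closed discs, not containing
$0$, centred at the values taken at $o$ by the nodes and by the $x_k/\qq$. Let $\eta_0,\dots,\eta_d$ be indeterminates.
On the union of the discs define $\Psi=\prod_k\psi_k$, where $\psi_k=\eta_k$ on the disc about $x_k/\qq$, and
$\psi_k(\phi)=(1-\qq\phi/X_k)^{-1}$ on the other discs. Then $\Psi$ is holomorphic in $\phi$ and in the parameters near
$o$. Put
\[
S(\eta):=\sum_{|\lambda|=m}c_{\lambda/\emptyset}\prod_{\bx\in\lambda}H(\chi_\bx)\Psi(\chi_\bx).
\]
By Step 1,
\begin{equation}\label{3.6}
Z_m(g_{\tau,f})=\sum_{e_0,\dots,e_d}\frac{[\eta_0^{e_0}\cdots\eta_d^{e_d}]\,S(\eta)}{\prod_k(\delta;\delta)_{e_k}} .
\end{equation}

Let $\Pi$ be the monic polynomial whose roots are the nodes. Integrating over the boundaries of the discs, set
\[
Q(\phi):=\frac{\phi}{2\pi{\rm i}}\oint\frac{\Pi(\zeta)-\Pi(\phi)}{\Pi(\zeta)\,(\zeta-\phi)}\,
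\frac{\Psi(\zeta)}{\zeta}\,d\zeta .
\]
This is Hermite's interpolation formula. The polynomial $Q$ is divisible by $\phi$ and agrees with $\Psi$ at every
node. Its coefficients are holomorphic near $o$, also where nodes coincide. Hence
$S(\eta)=\mathcal S\big(\prod_iH(\phi_i)Q(\phi_i)\big)$. By Corollary \ref{C4} and \eqref{3.6}, $Z_m(g_{\tau,f})$ is a
function holomorphic at $o$, divided by a nonzero polynomial in $q_1,q_2$ alone.

By \eqref{3.2}, $Z_m(g_{\tau,f})$ is also a function holomorphic at $o$, divided by a product of factors \eqref{3.3}.
If such a factor vanishes at $o$, then its $\xi_k$-derivative does not. It is therefore prime in the ring of holomorphic
germs, and it divides no nonzero function of $q_1,q_2$ alone. The two denominators are thus coprime, and so
$Z_m(g_{\tau,f})$ is holomorphic at $o$.

\emph{Step 3: the value.}
We may now approach $o$ with all $\xi_k=1$ and with $q_1,q_2$ generic. Apply the second part of Corollary \ref{C4}. The
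contents of a skew diagram $\lambda/\sigma$ of size $m$ are nodes, so we obtain the sum over single partitions
\[
S(\eta)=\sum_{\lambda\supset\sigma,\ |\lambda/\sigma|=m}c_{\lambda/\sigma}
\prod_{\bx\in\lambda/\sigma}f(\chi_\bx)\Psi(\chi_\bx)\prod_{k=1}^d\big(1-\qq\chi_\bx/(\delta y_k)\big).
\]
The last product vanishes at the cells $(R_k+r,C_k+s)$. This restricts the sum to
$[\lambda]_{r,s}\in\mathcal E(\tau)$.

The cells outside $\sigma$ with $\qq\chi=x_k$ at $o$ are $(R_{k+1}+re,C_k+se)$ with $e\ge1$, and for them
$1-\qq\chi/x_k=1-\delta^e$. So the effect of \eqref{3.6} is once more to replace $\Psi(\chi)$ by
$\prod_k(1-\qq\chi/x_k)^{-1}$. By \eqref{2.5},
\[
Z_m(g_{\tau,f})=\sum_{\substack{[\lambda]_{r,s}\in\mathcal E(\tau)\\ |\lambda/\sigma|=m}}
\frac{D_\sigma}{D_\lambda}\prod_{\bx\in\lambda/\sigma}f(\chi_\bx)
\prod_{k=1}^d\frac{1-\qq\chi_\bx/(\delta y_k)}{1-\qq\chi_\bx/y_k}.
\]
The cells outside $\sigma$ with $\qq\chi=y_k$ at $o$ are $(R_k+re,C_k+se)$ with $e\ge1$, and none of them belongs to
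$\lambda$. The last product therefore tends to $1$ at $o$, which gives \eqref{3.5}.
\end{proof}

\subsection{The $(q,t)$ duality --- proofs of Theorem \ref{T3} and Corollary \ref{C3}}\label{S3.3}

Set $(q_1,q_2)=(p^r,p^{-s})$, so that $\delta=1$. Let $\sigma^\vee$ be the diagram obtained from the conjugate $\tau'$
by replacing each cell by a block with $r$ rows and $s$ columns.

We first compare $\sigma$ with $\sigma^\vee$. The block in position $(I,J)$ has contents $p^{rs(J-I)}$ times those of
the first block. In the first block, the map $(i,j)\mapsto(r+1-i,s+1-j)$ sends $\chi$ to $1/(\qq\chi)$. Hence
$V_{\sigma^\vee}=\qq^{-1}V_\sigma^*$ as Laurent polynomials in $p$. This substitution preserves the first expression
for $T$ in \eqref{2.4}, so $D_{\sigma^\vee}=D_\sigma$. Therefore
\begin{equation}\label{3.7}
W_f(\sigma)=W_{f^\vee}(\sigma^\vee).
\end{equation}

Next, passing from $\tau$ to $\tau'$ replaces $x_k$ by $1/x_{d-k}$ and $y_k$ by $1/y_{d+1-k}$. It follows from
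\eqref{3.4} that $(g_{\tau,f})^\vee$ is $g_{\tau',f^\vee}$ with $\xi_k$ replaced by $1/\xi_{d-k}$. Also, writing
$f=f_{-1}\phi^{-1}+f_0+f_1\phi$ and using $\prod_kx_k=\prod_ky_k$, we find
\[
g_{\tau,f}(0)=-f_{-1}/\xi_d,\qquad g_{\tau,f}(\infty)=-f_1\xi_0/\qq .
\]
For generic $\xi$, no denominator in \eqref{3.2} vanishes at the present values of $q_1,q_2$, so Proposition \ref{P2}
applies. By Proposition \ref{P3} we may then let all $\xi_k\to1$ on both sides. In this limit the factors
$\mathcal A_\pm$ do not depend on $\tau$. Multiply by \eqref{3.7}, use \eqref{3.5}, and divide by the same identity for
$\tau=\emptyset$. The result is
\[
\frac{\sum_{[\lambda]_{r,s}\in\mathcal E(\tau)}W_f(\lambda)}{\sum_\lambda W_f(\lambda)}
=\frac{\sum_{[\lambda]_{r,s}\in\mathcal E(\tau')}W_{f^\vee}(\lambda)}{\sum_\lambda W_{f^\vee}(\lambda)} .
\]

Conjugation maps $\mathcal E(\tau)$ onto $\mathcal E(\tau')$, and $\mathcal E(\tau)$ consists of $\tau$ and of
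partitions of larger size. Only coarse grained diagrams of size at most $m/(rs)$ contribute to the coefficient of
$z^m$. For each coefficient, downward induction on $|\tau|$ therefore gives
\begin{equation}\label{3.8}
\frac{\sum_{[\lambda]_{r,s}=\tau}W_f(\lambda)}{\sum_\lambda W_f(\lambda)}
=\frac{\sum_{[\lambda]_{r,s}=\tau'}W_{f^\vee}(\lambda)}{\sum_\lambda W_{f^\vee}(\lambda)} .
\end{equation}
Since $[\lambda']_{s,r}$ is the conjugate of $[\lambda]_{r,s}$, Theorem \ref{T3} follows from \eqref{3.8} and
\eqref{2.6}.

For Corollary \ref{C3} take $f=1$. Then $f^\vee=f$, and the denominators in \eqref{3.8} cancel. Extract the coefficient
of $z^m$ and let $p\to1$, using
\[
\frac{(1-p)^{2m}}{D_\lambda}\to(-1)^m\prod_{\bx\in\lambda}
\frac1{(r\mathsf a+s\mathsf l+r)(r\mathsf a+s\mathsf l+s)} .
\]
The limit is proportional to the Jack measure with $\alpha=r/s$. \hfill$\square$

\begin{remark} $ $ \\
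1.~Two checks can be made by hand when $(r,s)=(2,1)$. The case $\tau=\emptyset$ of \eqref{1.5} is a case of Heine's
transformation,
\[
{}_2\phi_1(u,v;t;q,z)=\frac{(zuv/t;q)_\infty}{(z;q)_\infty}\,{}_2\phi_1(t/u,t/v;t;q,zuv/t),\qquad q=t^2 .
\]
For $m=5$, Corollary \ref{C3} equates the masses of $\{(3,2),(2,2,1)\}$ and $\{(2,1^3),(1^5)\}$. These are
$(90+252)/945$ and $(300+42)/945$. At $\alpha=2$ the Jack measure can be written in terms of Schur functions, and
related identities go back to Baik and Rains \cite{BR01}. \\
2.~There is a heuristic explanation in conformal field theory, which is not used in the proofs. The ensembles at
$\beta$ and $4/\beta$ are built from the two screening currents of one Virasoro algebra. When $\beta=2s/r$, the charge
of $r$ currents of one kind cancels that of $s$ currents of the other. Operator relations arising from this
cancellation are studied in \cite{TW15}.
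\end{remark}

\subsection{The Jacobi, Laguerre and Gaussian ensembles --- proof of Theorem \ref{T1}}\label{S3.4}

It suffices to treat coprime $r,s$. The general case follows by discarding further points, after rescaling $x$, $A$ and
$B$ as needed.

Take $(q,t)=(p^r,p^s)$ and the parameters \eqref{2.1} with $(N,a,b)=(r(n+1)-1,\,sA-2,\,sB-2)$. Put
$(N',a',b')=(s(n+1)-1,\,rA-2,\,rB-2)$. Comparing exponents of $p$ shows that
\[
ut/q=q^{N'},\qquad vt/q=t^{b'+1}q^{N'-1},\qquad zq/t=t^{a'+1}.
\]
These are the parameters \eqref{2.1} for $(N',a',b')$, with $q$ and $t$ exchanged. After clearing denominators, all the
series in \eqref{1.5} converge absolutely, by Proposition \ref{P1}. So \eqref{1.5} is an identity between
probabilities.

On the left hand side of \eqref{1.5}, let $\tau=[\lambda]_{r,s}$. Then $x_{kr}(\lambda)=p^{rs\tau_k}(1+O(1-p))$ as
$p\to1$, uniformly in $\lambda$. On the right hand side, the same formula holds for the point with index $ks$, where
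$\tau=[\lambda]_{s,r}$. Letting $p\to1$ and using Proposition \ref{P1} proves \eqref{1.3} for the Jacobi weight.

The Laguerre case follows on substituting $x\mapsto x/B$ and letting $B\to\infty$. The Gaussian case follows on setting
$B=A$, substituting $x\mapsto(1+x/\sqrt A)/2$, and letting $A\to\infty$. In both limits the PDFs converge in $L^1$, by
dominated convergence. \hfill$\square$

\subsection{The circular ensemble --- proof of Theorem \ref{T2}}\label{S3.5}

We may again assume that $r,s$ are coprime, and also that $n\ge2$. Let $\beta=2s/r$. We deduce the result from the
Jacobi case by moving contours. The cancellation of phases at a root of unity used below was employed for $s=1$ in
\cite{Fo09}.

Fix angles $0=\vartheta_1<\dots<\vartheta_n<2\pi$. Consider the function
\begin{equation}\label{3.9}
\prod_{l=1}^{rn}z_l^{sA-2}\prod_{1\le i<j\le rn}(z_j-z_i)^\beta ,
\end{equation}
in which $n$ variables are held at marked positions and the others are integrated over. Variables which share a curve
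are ordered along it, and branches are chosen continuously in all variables and parameters. We define two integrals.
\begin{itemize}
\item In $J_{r,s}(\vartheta;A)$ the marked positions are $e^{{\rm i}\vartheta_k}$. There are $r-1$ variables on each of
the $n$ arcs between them, with arguments in $[0,2\pi]$.
\item In $I_{r,s}(\vartheta;A,c)$, where $A>2$, the marked positions are $e^{c\vartheta_k}$. There are $r-1$ variables
on $[0,1]$, and $r-1$ on each curve $\{e^{cx}:\vartheta_k\le x\le\vartheta_{k+1}\}$ with $k<n$. For $c>0$ the integrand
is taken positive.
\end{itemize}

The function $J_{r,s}$ is entire in $A$. On the unit circle, $|z_j-z_i|^\beta$ is a constant phase times
$(z_j-z_i)^\beta(z_iz_j)^{-\beta/2}$. So for
\[
A=A_0:=1/r+1/s-n,
\]
the function $J_{r,s}\prod_ke^{{\rm i}\vartheta_k}$ is proportional to the PDF of the angles of
$\mathcal D_r\,\CE_{\beta,rn}$, measured from a uniformly chosen retained point. The number $A_0$ is symmetric in $r$
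and $s$. By rotation invariance, it is enough to prove that
\begin{equation}\label{3.10}
J_{r,s}(\vartheta;A)\,J_{s,r}(\tilde\vartheta;A)=J_{r,s}(\tilde\vartheta;A)\,J_{s,r}(\vartheta;A)
\end{equation}
for all $\vartheta,\tilde\vartheta$. By analyticity we may take $A>2$.

For $c>0$, the integral $I_{r,s}$ is homogeneous in the marked positions, of degree $rsn(A+n)-n(r+s+1)$. This degree is
symmetric in $r$ and $s$. If the largest marked position is scaled to $1$, then $I_{r,s}$ is proportional to the PDF of
every $r$-th point of $\ME_{\beta,rn-1}(x^{sA-2}(1-x)^\beta)$. Theorem \ref{T1} with $B=2/r+2/s$ now shows that
$I_{r,s}=K(A)\,I_{s,r}$, with $K(A)$ independent of $\vartheta$ and $c$. Both sides are holomorphic in the half disc
${\rm Re}\,c>0$, $|c|<2\pi/\vartheta_n$, and continuous up to $c={\rm i}$. So the relation holds at $c={\rm i}$. Thus
\eqref{3.10} will follow once we show that $J_{r,s}(\vartheta;A)$ equals $I_{r,s}(\vartheta;A,{\rm i})$ times a factor
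independent of $\vartheta$.

In $J_{r,s}$, fix all variables except the $r-1$ on the last arc, which runs from $e^{{\rm i}\vartheta_n}$ to
$e^{2\pi{\rm i}}$. Deform this arc, through simple arcs with the same endpoints, inside the unit disc slit along
$[0,1]$. The integral over the ordered $(r-1)$-tuples is unchanged, by Stokes' theorem. Indeed the integrand is
holomorphic and bounded, and it vanishes when two variables meet or when one reaches an endpoint. Push the arc onto the
rest of the boundary. It then runs clockwise from $e^{{\rm i}\vartheta_n}$ to $1$, along the upper side of the slit to
$0$, and back along the lower side.

Split the result according to the number of moving variables on each arc and on each side of the slit. Suppose that
$j\ge1$ of them lie on one of the first $n-1$ arcs, which already carries $r-1$ integration variables. A moving variable
gains the phase $\epsilon=e^{\pi{\rm i}\beta}$ each time it passes one of these. Apart from this phase, all
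interleavings of the two ordered sets give the same integral. The sum over interleavings therefore has the factor
\[
\prod_{i=1}^j\frac{1-\epsilon^{r-1+i}}{1-\epsilon^i},
\]
a Gaussian binomial coefficient. It vanishes, because $\epsilon=e^{2\pi{\rm i}s/r}$ is a primitive $r$-th root of unity
and $1\le j\le r-1$. In the remaining terms all the moving variables are on the slit. Each interleaving of the variables
on its two sides then gives $I_{r,s}(\vartheta;A,{\rm i})$ times a phase independent of $\vartheta$. This proves the
claim. \hfill$\square$

\section{Application to local statistics, and a converse}\label{S4}

\subsection{The bulk and the soft edge --- proof of Corollary \ref{C1}}\label{S4.1}

The angles of $\CE_{\beta,N}$, multiplied by $N/(2\pi)$, converge in law to ${\rm Sine}_\beta$ \cite{KS09,Na14}. The
operation $\mathcal D_r$ may be carried out by numbering from the first point to the right of the origin. This numbering
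is continuous at almost every limiting configuration, since the limit is simple and has no point at the origin.
Multiplying the angles in Theorem \ref{T2} by $n/(2\pi)$ and letting $n\to\infty$ gives the first identity.

At the edge we use \cite[Th.~1.1]{RRV11}. It states that if $\mathbf v$ has law $\ME_{\beta,N}(e^{-\beta x^2/4})$, then
the sequence $N^{1/6}(2\sqrt N-v_{N+1-j})$, $j\ge1$, converges to $(\Lambda_j(\beta))_{j\ge1}$ in finite dimensional
distributions. In the Gaussian case of Theorem \ref{T1} we have $\mathbf v=\sqrt{2r}\,\mathbf x$ and $N+1=r(n+1)$.
Hence, jointly in $k$,
\[
n^{1/6}\big(2\sqrt n-\sqrt2\,x_{(n+1-k)r}\big)\to r^{-2/3}\Lambda_{kr}(2s/r)=(2rs)^{-1/3}E_{kr}(2s/r).
\]
The same holds for $\mathbf y$ with $r$ and $s$ exchanged, and \eqref{1.3} gives the second identity. \hfill$\square$

\subsection{General real $\beta$ --- proof of Corollary \ref{C2}}\label{S4.2}

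The $\Lambda_k(\beta)$ are the Dirichlet eigenvalues of $-d^2/dx^2+x+2\beta^{-1/2}\mathsf B'(x)$ on $x>0$, where
$\mathsf B$ is a Brownian motion. They are given by the min-max principle, on a form domain independent of $\beta$
\cite{RRV11}. We rescale this operator, as was done by Pedreira \cite{Pe22} to compare Tracy--Widom laws. The
substitution $x=\beta^{-1/3}y$ and Brownian scaling show that $(E_k(\beta))_{k\geq1}$ has the law of the spectrum of
\[
-\beta\frac{d^2}{dy^2}+y+2\mathsf B'(y).
\]
Use the same $\mathsf B$ for all $\beta$. Then the min-max principle shows that each $E_k(\beta)$ is almost surely
strictly increasing in $\beta$.

Put $\beta_0=2l/k$. By Corollary \ref{C1}, $E_k(\beta_0)\eqd E_l(4/\beta_0)$. For $\beta<\beta_0$ we have, almost
surely,
\[
E_k(\beta)<E_k(\beta_0),\qquad E_l(4/\beta_0)<E_l(4/\beta).
\]
So $E_k(\beta)$ is stochastically dominated by $E_l(4/\beta)$, and the two laws differ. For $\beta>\beta_0$ both
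inequalities are reversed. \hfill$\square$

\subsection{Necessity of the relation between the parameters}\label{S4.3}

Comparing the probabilities of small gaps, as in the heuristic discussion of \cite{Fo09}, shows that Theorem \ref{T1}
gives the complete list of pairs.

\begin{proposition}\label{P4}
Let $n\ge3$ and $\beta\ne\tilde\beta$. Suppose that \eqref{1.3} holds for ensembles with parameters
$\beta,\tilde\beta$, sizes $r(n+1)-1$ and $s(n+1)-1$, and Gaussian weights of any variances. Then $\beta=2s/r$ and
$\tilde\beta=2r/s$.
\end{proposition}

\begin{proof}
As $\varepsilon\to0$, $\Pr(x_{i+j}-x_i<\varepsilon)$ lies between two positive multiples of
$\varepsilon^{j+\beta j(j+1)/2}$. For the upper bound, estimate each difference within the cluster by $\varepsilon$. For
the lower bound, restrict the cluster and the other points to fixed separated intervals. Apply this to $x_{2r}-x_r$ and
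$x_{3r}-x_r$, and to their counterparts for $\mathbf y$. Equality of the exponents gives
\[
\beta r^2/2=\tilde\beta s^2/2=:L,\qquad r+L/r=s+L/s .
\]
Since $\beta\ne\tilde\beta$ we have $r\ne s$, and hence $L=rs$.
\end{proof}

\begin{remark} $ $ \\
1.~The ensemble of \S\ref{S2.1} lives on a one-sided $q$-lattice. The $(q,t)$ Gaussian ensemble of \cite{BF25}, with the
Al-Salam and Carlitz weight, lives on a two-sided lattice and is not covered by Theorem \ref{T3}. We expect an analogous
identity there, but have not proved one. \\
2.~For irrational $\beta$, Corollary \ref{C2} compares one eigenvalue at a time. We leave open whether there is a single
coupling in which the points $E_k(\beta)$ and $E_l(4/\beta)$ occur in the same order as the numbers $k\beta$ and $2l$.
\end{remark}

\end{document}
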